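\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\eps{\varepsilon}
\def\I{\mathcal I}
\def\En{\mathcal E}
\def\U{\mathcal U}
\def\one{{\bf 1}}

\title{Random walk on slowly varying supercritical percolation\\ and limit diffusion with memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the scaling limit of the random walk on supercritical dynamical percolation in $\mathbb Z^d$, $d\ge2$, as the refresh rate $\mu$ tends to zero. On the time scale $1/\mu$, for almost every trajectory of the environment, the walk converges to a Brownian motion that is repeatedly stopped for random periods. This limit is not Markov, but it becomes Markov when the residual trapping time is added as a second component. We derive the evolution equation with memory for the spatial component and describe its kernel. Under the annealed law we also identify the limits on all shorter and all longer time scales. The results hold for every $p\in(p_c,1)$ and for every ergodic reversible finite range dynamics of the edges.
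\end{abstract}

\section*{Introduction}

This work is devoted to a random walk in $\mathbb Z^d$, $d\ge 2$, that jumps across the open edges of a slowly changing supercritical percolation configuration. The basic example is the random walk on dynamical percolation of Peres, Stauffer and Steif \cite{PSS}, in which each edge is refreshed at rate $\mu$ and is then open with probability $p$. As was stressed in \cite{PSS}, the interesting regime is $\mu\to0$. In this regime the walk diffuses while it is on the infinite cluster, and a finite cluster holds it for a time of order $1/\mu$. Our aim is to determine the resulting scaling limit. We measure time in units of $1/\mu$, so that the edges change at rates of order one and the walk $X_t$ jumps at a large rate $\eps^{-2}$, and we study $Z^\eps_t=\eps X_t$ as $\eps\to0$.

We supplement $Z^\eps_t$ with the time $k^\eps_t$ that remains until the walk is next on the infinite cluster. The main result, Theorem \ref{T2}, says that for almost every environment the pair $(Z^\eps,k^\eps)$ converges in law to a Markov process $(Z,k)$. While $k=0$, the component $Z$ is a Brownian motion with the diffusion constant of the static infinite cluster. At a rate $\kappa$ the component $k$ jumps to a positive value with law $\nu$. It then decreases at unit speed, and $Z$ is frozen until $k$ is zero again. Both $\kappa$ and $\nu$ are deterministic, and the environment survives only in the law of $k_0$. For dynamical percolation $\kappa=p(1-p)\theta'(p)/\theta(p)$, where $\theta$ is the percolation probability. The process $Z$ alone is not Markov, and it is governed by an equation of double porosity type.

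The main difficulty is the trapping rate. The walk is trapped only if it stands on a piece of the infinite cluster at the very instant when this piece is cut off. One therefore needs the values of the heat kernel at isolated points of space-time, and energy estimates do not control such values. We obtain them by running the walk backwards from each of these points. The other tools are Nash's method \cite{Na}, the forward-backward martingale decomposition \cite{LZ}, and the corrector of the static cluster \cite{KV,DFGW}.

For fixed $\mu>0$ the annealed invariance principle was proved in \cite{PSS} and the quenched one in \cite{BR}. For $\mu=0$ the quenched invariance principle on the infinite cluster is due to \cite{SS,BB,MP}. In all these works the limit is a Brownian motion.

For small $\mu$ and $p>p_c$, mixing and exit times were estimated up to logarithmic factors in \cite{PSoS}, and it was shown in \cite{G+} that the mean squared displacement is of order $t$ uniformly in $\mu$. Zuo and Peres \cite{ZP} proved that the diffusion constant is monotone in $\mu$, identified its limit as $\mu\to0$, and found its order for $d\ge11$. These results are either estimates or statements in which $t\to\infty$ is taken first. To our knowledge, the limit law of the supercritical walk as $\mu\to0$ and $t\to\infty$ together was not known, even for one-dimensional distributions under the annealed measure.

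Memory terms are classical in the homogenization of static high-contrast media; see \cite{ADH} and, for random media, \cite{BDG}. For periodic high-contrast media the technique of adding a component to the process in order to get a Markov limit was developed by Piatnitski and Zhizhina \cite{PZ1,PZ2}. In those models the slow phase is fixed and is entered by rare jumps. Here the walk never jumps from one phase to the other, and the exchange is produced by the motion of the phases. Time-changed Brownian motions also arise in static media with heavy-tailed traps \cite{BC}.

Section \ref{S1} describes the model and defines the effective parameters. In Section \ref{S2} we study one cycle of the motion, that is, a stay on the infinite cluster followed by a stay outside it. The invariance principle is proved in Section \ref{S3}, and the memory kernel is studied in Section \ref{S4}. Section \ref{S5} treats the remaining time scales. The Appendix contains the proof of the averaging result used in Section \ref{S2}.

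\section{Problem setup}\label{S1}

Fix $d\ge2$ and $p\in(p_c,1)$. Let $\pi$ be the Bernoulli measure with parameter $p$ on configurations $\omega$ of open ($\omega(e)=1$) and closed ($\omega(e)=0$) edges of $\mathbb Z^d$. We write $\langle\cdot\rangle$ for the mean under $\pi$, $\I=\I(\omega)$ for the set of vertices in infinite clusters, and $\theta=\pi(0\in\I)\in(0,1)$. Distances in $\mathbb Z^d$ are taken in the maximum norm, $B_\rho(x)$ is the lattice ball, and $B_\rho=B_\rho(0)$.

The edges evolve according to the generator
$$
\mathcal Gf(\omega)=\sum_\Lambda c_\Lambda(\omega)\big(f(\omega^\Lambda)-f(\omega)\big),
$$
where $\Lambda$ runs over finite sets of edges and $\omega^\Lambda$ is obtained by flipping the edges in $\Lambda$. We make two assumptions.
\begin{itemize}
\item[(A1)] The rates $c_\Lambda\ge0$ are translation invariant and of finite range: for some $r_0$, the rate $c_\Lambda$ vanishes if $\mathrm{diam}\,\Lambda>r_0$, and it depends only on the edges within distance $r_0$ of $\Lambda$.
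\item[(A2)] The measure $\pi$ is reversible and ergodic for $\mathcal G$.
\end{itemize}
For \emph{dynamical percolation} each edge opens at rate $p$ and closes at rate $1-p$. Another example is the stirring dynamics, in which adjacent edges exchange their states. A third is the constrained dynamics in which an edge is refreshed only when an adjacent edge is open. No rate of mixing is assumed.

Let $\eta=(\eta_t)_{t\in\mathbb R}$ be the stationary right-continuous process with generator $\mathcal G$ and marginal $\pi$. Denote its law by $\mathbf P$, and put $\I_t=\I(\eta_t)$. The law $\mathbf P$ is invariant under time reversal and under the space-time shifts $\tau_{t,x}$. It is ergodic under the spatial shifts $\tau_x$, because on a bounded time interval the graphical construction represents $\eta$ as a factor of an i.i.d.\ field. Since the rates are bounded, for each edge $e$ and each $F\ge0$
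\begin{equation}\label{flip}
\mathbf E\sum_{t\in(0,T]:\ e\text{ flips at }t}F(\eta_{t-})\le CT\langle F\rangle .
\end{equation}

Given $\eta$, the walk $X$ jumps across each adjacent open edge at rate $\eps^{-2}$. Its law when started from $x$ at time $s$ is $P^\eps_{s,x}$. The annealed law is $\mathbb P^\eps=\mathbf P\otimes P^\eps_{0,0}$, and $Z^\eps=\eps X$. For dynamical percolation, $X_t$ is the walk of \cite{PSS} at time $t/\mu$, with $\eps^2=2d\mu$. The jump rates are symmetric, so the transition matrices of $X$ are doubly stochastic.

We need two known facts about static percolation. Here $\partial S$ is the set of open edges leaving $S$, and connectedness refers to open edges.

\medskip\noindent
{\bf Theorem} \cite[Theorems 1.1 and 1.2]{Pe}, \cite{KZ}. {\sl There are $\alpha,c,C>0$ such that for all $M\ge1$}
\begin{equation}\label{iso}
\pi\big(\exists\text{ connected }S\ni0:\ M\le|S|<\infty,\ |\partial S|\le\alpha|S|^{1-1/d}\big)\le Ce^{-cM^{1-1/d}} .
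\end{equation}
{\sl In particular, the size of the cluster of the origin has a finite mean on the event $\{0\notin\I\}$.}

\medskip\noindent
{\bf Theorem} \cite[Section 2]{Ba}, \cite{AP}. {\sl There is $C$ such that, for $\pi$-a.e.\ $\omega$ with $0\in\I$, all $n\ge n_0(\omega)$ and all functions $v$,}
\begin{equation}\label{poin}
\min_{m\in\mathbb R}\sum_{x\in\I\cap B_n}(v(x)-m)^2\le Cn^2\sum_{\{x,y\}\subset B_{Cn}\text{ open}}(v(x)-v(y))^2 .
\end{equation}

\medskip
We next recall the corrector \cite{DFGW,BB,MP}. Below $z$ runs over the $2d$ unit lattice vectors. Consider $\mathbb R^d$-valued fields with $\psi(\tau_z\omega,-z)=-\psi(\omega,z)$ and finite norm $\|\psi\|^2=\langle\sum_z\omega(0,z)|\psi(\omega,z)|^2\rangle$. Examples are the field $z$ and the gradients $\nabla f(\omega,z)=f(\tau_z\omega)-f(\omega)$ of local $\mathbb R^d$-valued functions $f$. Let $\Phi$ be the projection of $z$ on the orthogonal complement of these gradients. Then
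\begin{equation}\label{corr}
\inf_f\|z-\nabla f-\Phi\|=0,\qquad \sum_z\omega(0,z)\Phi(\omega,z)=0\quad\pi\text{-a.s.}
\end{equation}
On each cluster $\Phi$ is the gradient of a harmonic function, so it vanishes on finite clusters. By orthogonality and lattice symmetry, the matrices $\Gamma=\sum_z\omega(0,z)\Phi\otimes\Phi$ and $\Gamma'=\sum_z\omega(0,z)\Phi\otimes z$ satisfy
\begin{equation}\label{sigma}
\langle\Gamma\rangle=\langle\Gamma'\rangle=\theta\sigma^2\,\mathrm{Id}.
\end{equation}
Here $\sigma^2>0$ is the diffusion constant of the walk with unit jump rates on the static infinite cluster.

Under $\mathbb P^\eps$ the environment seen from the walk, $\xi_t=\tau_{X_t}\eta_t$, is a stationary reversible Markov process. Its marginal is $\pi$ and its generator is $\mathcal G+\eps^{-2}\mathcal A$, where $\mathcal Af=\sum_z\omega(0,z)\nabla f(\omega,z)$. Note that $2(e^{-x}-1+x)/x^2\le3/(1+x)$ for $x>0$. The spectral theorem and the operator monotonicity of the inverse therefore give, for $g\in L^2(\pi)$,
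\begin{equation}\label{var}
\mathbb E^\eps\Big|\frac1T\int_0^Tg(\xi_t)dt\Big|^2\le3\min\Big\{\big\langle g\,(1-T\mathcal G)^{-1}g\big\rangle,\ \big\langle g\,(1-T\eps^{-2}\mathcal A)^{-1}g\big\rangle\Big\}.
\end{equation}
By (A2), if $\langle g\rangle=0$, the right-hand side tends to zero as $T\to\infty$, uniformly in $\eps$.

\medskip
We now describe the traps. Let $C_t(x)$ be the vertex set of the cluster of $x$ in $\eta_t$ if this cluster is finite, and let $C_t(x)=\star$ otherwise.

\begin{lemma}\label{Lmarks}
Almost surely, each function $t\mapsto C_t(x)$ is a right-continuous step function whose jumps occur at flip times of edges. The mean number of its jumps in $(0,1]$ is finite.
\end{lemma}

\begin{proof}
Let $C^R_t=C_t(0)$ if this is a subset of $B_R$, and $C^R_t=\star$ otherwise. This is a local function of $\eta_t$. A jump of $C^R$ from a finite set $S$ requires a flip of one of at most $2d|S|$ edges. By \eqref{flip} and \eqref{iso}, the mean number of such jumps in $(0,1]$ is bounded uniformly in $R$. The number of jumps from $\star$ exceeds their number by at most one.

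Since $C^R$ is a function of $C^{R+1}$, the sets of jump times increase with $R$. Their union thus has a finite mean number of points in $(0,1]$. Finally, for each $t$ we have $C_t(0)=C^R_t$ for all large $R$.
\end{proof}

We call $(t,x)$ a \emph{mark} if $C_t(x)\ne C_{t-}(x)$, and an \emph{entry mark} if in addition $C_{t-}(x)=\star$. Define a finite measure $Q$ on environments by
$$
Q[G]=\mathbf E\sum_{t\in(0,1]:\ (t,0)\text{ entry mark}}G(\tau_{t,0}\eta).
$$
By (A2) each vertex enters and leaves $\I_t$ infinitely often, so $Q[1]>0$. For bounded $G$ the spatial ergodic theorem gives, almost surely, for all bounded intervals $J$ and cubes $\square\subset\mathbb R^d$,
\begin{equation}\label{erg}
\eps^d\sum_{\text{entry marks }(t,x):\ t\in J,\ \eps x\in\square}G(\tau_{t,x}\eta)\ \longrightarrow\ |J|\,|\square|\,Q[G].
\end{equation}
The annealed mean number of marks met by the walk during $(0,T]$ does not depend on $\eps$. Indeed, by translation invariance and double stochasticity it equals
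\begin{equation}\label{met}
\mathbf E\sum_{t\in(0,T]:\ (t,0)\text{ mark}}\ \sum_xP^\eps_{0,-x}(X_t=0)=CT .
\end{equation}

Suppose the walk starts from $(t_0,y_0)=(s,x)$ with $x\notin\I_s$. As long as $S_i=C_{t_i}(y_i)$ is finite, let $t_{i+1}$ be the first time after $t_i$ at which $S_i$ is not a cluster, and let $y_{i+1}=X_{t_{i+1}}\in S_i$. The points $(t_i,y_i)$, $i\ge1$, are marks. We stop when $y_i\in\I_{t_i}$, and call the resulting sequence the \emph{record} of the sojourn. Its \emph{duration} is the last $t_i$ minus $s$.

The \emph{limit record} is built by the same rule, except that $y_{i+1}$ is chosen uniformly in $S_i$. Denote the laws of the record and of the limit record by $\Pi^\eps_{s,x}$ and $\Pi_{s,x}$.

\begin{lemma}\label{Lrec}
Almost surely, for all $(s,x)$ with $x\notin\I_s$, the limit record is $\Pi_{s,x}$-a.s.\ finite, and $\Pi^\eps_{s,x}\to\Pi_{s,x}$ in total variation.
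\end{lemma}

\begin{proof}
On some interval just before $t_{i+1}$ the open edges of $S_i$ form a fixed finite connected graph. Hence the conditional law of $y_{i+1}$ tends to the uniform law on $S_i$. For each $n$, the law of the first $n$ steps of the record therefore converges in total variation. It remains to show that the limit record is finite. Moving $s$ slightly to the right does not change its later terms, so it suffices to treat rational $s$, and by stationarity $(s,x)=(0,0)$.

If the record of the walk has $n$ steps, then either the walk meets $n$ marks in $(0,T]$, or it stays outside $\I_t$ throughout $[0,T]$. By \eqref{met} the first event has annealed probability at most $CT/n$. By \eqref{var} with $g=\one_{\{0\in\I\}}-\theta$, the probability of the second tends to zero as $T\to\infty$, uniformly in $\eps$. Let $\eps\to0$, then $n\to\infty$, then $T\to\infty$.
\end{proof}

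Let $\nu_\eta$ be the law of the duration under $\Pi_{0,0}$, and put $\nu_\eta=\delta_0$ if $0\in\I_0$. The effective trapping rate and the effective law of the trapping time are
\begin{equation}\label{kappa}
\kappa=\frac{Q[1]}\theta\in(0,\infty),\qquad \nu(\cdot)=\frac{Q[\nu_\eta(\cdot)]}{Q[1]} .
\end{equation}
By Lemma \ref{Lrec}, $\nu$ is a probability measure on $(0,\infty)$.

\section{Convergence of one cycle}\label{S2}

In this section we follow the walk from a point of the infinite cluster until it is trapped and released again. For the walk started at time $s$ put
$$
\zeta=\inf\{t\ge s:X_t\notin\I_t\},\qquad q(s,x;t,y)=P^\eps_{s,x}(X_t=y,\ \zeta\ge t).
$$
By right-continuity, $\zeta\ge t$ means that $X_r\in\I_r$ for almost every $r\in(s,t)$. This condition is symmetric in time. Hence $q(s,x;t,y)$ is also the probability that the walk run backwards from $(t,y)$ reaches $(s,x)$ without being trapped. The reversed environment has law $\mathbf P$ and the same marks, so each lemma below has a backward version. The Dirichlet form at time $t$ is
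$$
\En_t(u,v)=\frac12\sum_{y,z}\eta_t(y,y+z)\big(u(y+z)-u(y)\big)\big(v(y+z)-v(y)\big),\qquad \En_t(u)=\En_t(u,u).
$$
Throughout, $\gamma=1/(4d)$.

\begin{lemma}\label{Lnash}
There is $C=C(d,p)$ such that, almost surely, for every $L$ and all small $\eps$,
$$
q(s,x;t,y)\le C\eps^d(t-s)^{-d/2}
$$
whenever $s,t\in[-L,L]$, $t-s\ge\eps^{2-\gamma}$ and $\min(|x|,|y|)\le L/\eps$.
\end{lemma}

\begin{proof}
Put $N=\lceil\eps^{-3}\rceil$ and $M=(\log N)^3$. Let $\mathcal B_N$ be the event that some connected $S\subset B_N$ has $|S|\ge M$ and $|\partial S|\le\alpha|S|^{1-1/d}$. If $\eta_t\in\mathcal B_N$ for some $t\in[-L,L]$, then either $\eta_L\in\mathcal B_N$, or an edge touching $B_N$ flips at a time $r\in(-L,L]$ with $\eta_{r-}\in\mathcal B_N$. By \eqref{flip} this has probability at most $(1+CLN^d)\pi(\mathcal B_N)$, which is summable in $N$ by \eqref{iso}. So for small $\eps$ it does not occur.

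Every finite connected subset of $\I_t$ has a boundary edge. Splitting a set $S\subset\I_t\cap B_N$ into components, we get $|\partial S|\ge c|S|\min(|S|^{-1/d},M^{-1})$. By Cheeger's inequality, $\En_t(v)\ge c\min(|S|^{-2/d},M^{-2})\|v\|_2^2$ for $v$ supported in $S$.

Now let $v\ge0$ be supported in $\I_t\cap B_N$, with $\|v\|_1\le1$ and $\|v\|_2^2=w$. The function $(v-w/4)_+$ has squared norm at least $w/2$, and its support has at most $4/w$ points. Therefore
$$
\En_t(v)\ge c\,w\min(w^{2/d},M^{-2}).
$$

Let $q_N$ be the kernel $q$ with additional killing outside $B_N$, and let $w(t)=\|q_N(s,x;t,\cdot)\|_2^2\le1$. At the finitely many times of marks in $B_N$ the function $w$ can only decrease. Between these times $w'\le-c\eps^{-2}w\min(w^{2/d},M^{-2})$ almost everywhere. Thus $w$ falls below $M^{-d}$ within time $C\eps^2M^2\log M$, and $w(t)\le C\eps^d(t-s)^{-d/2}$ for $t-s\ge\frac12\eps^{2-\gamma}$.

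The same holds backwards in time. The Chapman--Kolmogorov equation at the midpoint and the Cauchy--Schwarz inequality give the desired bound for $q_N$. Finally, $q-q_N\le e^{-cN}$, since leaving $B_N$ from $B_{L/\eps}$ requires at least $N/2$ jumps.
\end{proof}

The next lemma holds in every environment. A related annealed estimate was obtained by the same decomposition in \cite{G+}.

\begin{lemma}\label{Ldisp}
For $h\ge\eps^2$ and $\rho,r\ge1$,
$$
\sum_{y\in B_\rho(x)}P^\eps_{s,y}\Big(\sup_{t\le h}|X_{s+t}-y|>r\Big)\le C(\rho+r)^d\exp\big(-\eps r/(2\sqrt h)\big).
$$
\end{lemma}

\begin{proof}
Closing the edges that leave $B=B_{\rho+r+1}(x)$ does not change the left-hand side. Start the modified walk from the uniform law on $B$, which is invariant. Its time reversal on $[s,s+h]$ is the walk in the reversed environment, and both walks have the same local drift. Let $M$ and $\hat M$ be their martingale parts. Subtracting the two decompositions gives, at all times of continuity,
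$$
2(X_{s+t}-X_s)=M_t-(\hat M_h-\hat M_{h-t}).
$$
So a displacement larger than $r$ forces $\sup|M|>r/2$ or $\sup|\hat M|>r/2$. For each coordinate $M^i$ and $|\lambda|\le1$, the process $\exp(\lambda M^i_t-C\lambda^2\eps^{-2}t)$ is a supermartingale, and likewise for $\hat M^i$. Apply the maximal inequality with $\lambda=\pm\eps/\sqrt h$ and multiply by $|B|$.
\end{proof}

We say that $(s,x)$ is \emph{$m$-regular} if, for all $h\in(0,1/m]$ and $\rho\ge1$, the set $(s,s+h]\times B_\rho(x)$ contains at most $\sqrt h\,\rho^d$ marks. \emph{Backward $m$-regular} points are defined in the same way with $[s-h,s)$.

\begin{lemma}\label{Lreg}
Almost surely, every point $(0,x)$ and every mark is $m$-regular and backward $m$-regular for some $m\in\mathbb N$.
\end{lemma}

\begin{proof}
Let $n_j(y)$ be the number of marks in $(0,2^{-j}]\times\{y\}$. Its mean is $C2^{-j}$. By Wiener's maximal ergodic inequality,
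$$
\mathbf P\Big(\sup_{\rho\ge1}\rho^{-d}\sum_{y\in B_\rho(x)}n_j(y)>2^{-(j+1)/2}\Big)\le C2^{-j/2}.
$$
By the Borel--Cantelli lemma, all points $(0,x)$ are regular.

Let $s$ be the $n$-th flip time of a given edge after a given integer time. Flipping finitely many edges preserves $\pi$-null sets, so by \eqref{flip} the law of $\eta_s$ is absolutely continuous with respect to $\pi$. By the strong Markov property all points $(s,x)$ are regular. These countably many times include the times of all marks. The backward statement follows by time reversal.
\end{proof}

\begin{lemma}\label{Lshort}
Almost surely, for all $L,m,R\ge1$ and $\delta\in(0,1/m]$, the following holds for small $\eps$. If $(s,x)$ is $m$-regular, $x\in\I_s$, $|s|\le L$ and $|x|\le L/\eps$, then
$$
P^\eps_{s,x}\Big(\zeta\le s+\delta\ \text{ or }\ \sup_{t\le\delta}|Z^\eps_{s+t}-\eps x|>R\sqrt\delta\Big)\le C\big(R^{-1}+R^d\sqrt\delta\big),
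$$
where $C=C(d,p)$.
\end{lemma}

\begin{proof}
Put $h_j=2^{-j}\delta$ and $\rho_j=R2^{\gamma j}\sqrt{h_j}/\eps$ for $0\le j\le n$, where $n$ is the largest index with $h_n\ge\eps^{2-\gamma}$. Let $F_j$ be the event that $\zeta>s+h_j$ and that the walk stays in $B_{\rho_j}(x)$ up to time $s+h_j$. We have to bound the probability of $F_0^c$.

Since $\rho_n$ is of order $\eps^{-5\gamma/2+\gamma^2}$, we have $\eps^{-2\gamma}\le\rho_n\le\eps^{-5\gamma/2}$ for small $\eps$. By regularity, the number of marks in $(s,s+h_n]\times B_{\rho_n}(x)$ is at most $\sqrt2\,\eps^{1-\gamma/2-5/8}<1$, so there are none. The mean number of jumps of the walk in this time is at most $4d\eps^{-\gamma}$. Hence $P^\eps_{s,x}(F_n^c)\le4d\eps^\gamma$.

On $F_{j+1}\setminus F_j$ one of two things happens during $(s+h_{j+1},s+h_j]$. The first is that the walk moves by more than $\rho_j-\rho_{j+1}\ge c\rho_j$. By Lemmas \ref{Lnash} and \ref{Ldisp}, this has probability at most $C(R2^{\gamma j})^d\exp(-cR2^{\gamma j})$. The second is that the walk is trapped at a mark in $B_{\rho_j}(x)$. By Lemma \ref{Lnash} and regularity, this has probability at most
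$$
C\eps^dh_j^{-d/2}\sqrt{h_j}\,\rho_j^d=CR^d\sqrt\delta\,2^{-j/4}.
$$
Summing over $j$ completes the proof.
\end{proof}

A record started from $(s,x)$ is called \emph{$j$-good} if it is finite, all its finite clusters $S_i$ lie in $B_j(x)$, and its last point is $j$-regular. Let $D^\eps$ be the duration of the sojourn that begins at time $\zeta$; we put $D^\eps=\infty$ if $\zeta=\infty$ or if the sojourn never ends.

\begin{theorem}\label{T1}
For $\mathbf P$-a.e.\ $\eta$ the following holds. Let $m$ be fixed, and let $(s_\eps,x_\eps)$ be $m$-regular points with $x_\eps\in\I_{s_\eps}$, such that $s_\eps$ and $\eps x_\eps$ are bounded. Then, under $P^\eps_{s_\eps,x_\eps}$,
$$
\big(Z^\eps_{(s_\eps+\,\cdot\,)\wedge\zeta}-\eps x_\eps,\ \zeta-s_\eps,\ D^\eps\big)\ \Rightarrow\ \big(\sigma W_{\cdot\,\wedge\mathbf e},\ \mathbf e,\ D\big).
$$
Here $W$ is a standard Brownian motion in $\mathbb R^d$, $\mathbf e$ is exponential with rate $\kappa$, $D$ has law $\nu$, and the three are independent. Moreover,
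\begin{equation}\label{good}
\lim_{j\to\infty}\liminf_{\eps\to0}P^\eps_{s_\eps,x_\eps}\big(\zeta<\infty\text{ and the record from }(\zeta,X_\zeta)\text{ is $j$-good}\big)=1 .
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $s_\eps\to s$ and $\eps x_\eps\to x$. We write $P^\eps$ and $E^\eps$ for $P^\eps_{s_\eps,x_\eps}$ and its expectation.

\medskip\noindent{\it Tightness.}
Choose $R$ large and then $\delta$ small. By Lemma \ref{Lshort}, with probability close to one the walk is not trapped during $[s_\eps,s_\eps+\delta]$ and $Z^\eps$ moves by at most $R\sqrt\delta\le1$. Restricted to this event, the law of $X_{s_\eps+\delta}$ gives mass at most $C_\delta\eps^d$ to each vertex, by Lemma \ref{Lnash}. By double stochasticity the same bound holds at all later times.

We apply Lemma \ref{Ldisp} twice on this event. The probability that $Z^\eps$ then moves by more than $L\ge1$ within time $T$ is at most $C_\delta L^de^{-L/(2\sqrt T)}$. The probability that it does not, but moves by more than $r\le1$ within one of $T/h$ consecutive intervals of length $h$, is at most $C_\delta L^d(T/h)e^{-r/(2\sqrt h)}$. Hence the paths are tight, and their limits are continuous.

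Let $(Y,\bar\zeta,\bar D)$ be a subsequential limit of $(Z^\eps_{\cdot\wedge\zeta},\zeta,D^\eps)$, where the last two components may be infinite. Then $Y_s=x$ and $Y_t=Y_{t\wedge\bar\zeta}$. By Lemma \ref{Lshort}, $\bar\zeta>s$ almost surely.

\medskip\noindent{\it Averaging.}
Fix $s<a_0<a<b$, where $a$ and $b$ are not atoms of $\bar\zeta$. Let $\Psi$ be a continuous $[0,1]$-valued function of the values of the stopped path at finitely many times in $(s,a_0]$. For $t\ge a_0$ put
$$
u(t,y)=\eps^{-d}E^\eps[\Psi;\ X_t=y,\ \zeta\ge t].
$$
By the Markov property and Lemma \ref{Lnash}, for small $\eps$
\begin{equation}\label{u}
u(t,y)=\sum_{y'}u(a_0,y')\,q(a_0,y';t,y),\qquad 0\le u\le C_0,\qquad\eps^d\sum_yu(a_0,y)\le1,
\end{equation}
with $C_0$ independent of $\eps$. For almost every $t$, the function $u(t,\cdot)$ vanishes outside $\I_t$. Killing decreases the $\ell^2$ norm. So the energy inequality in finite boxes and Fatou's lemma show that \eqref{u} implies
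\begin{equation}\label{energy}
\int_{a_0}^b\eps^{d-2}\En_t(u(t,\cdot))\,dt\le C_0/2 .
\end{equation}
For $\varphi\in C_c^\infty(\mathbb R^d)$ denote
$$
\U_\eps(\varphi)=\int_a^b\eps^d\sum_yu(t,y)\varphi(\eps y)\,dt .
$$

\begin{proposition}\label{P1}
Let $g\in L^1(\pi)$ vanish on $\{0\notin\I\}$, and let $G$ be a bounded measurable function of $\eta$. For $\mathbf P$-a.e.\ $\eta$, all $a_0<a<b$, all $\varphi\in C_c^\infty(\mathbb R^d)$ and all families $u=u^\eps$ satisfying \eqref{u}, we have, as $\eps\to0$,
\begin{align}
\int_a^b\eps^d\sum_yu(t,y)\varphi(\eps y)\,g(\tau_y\eta_t)\,dt&=\frac{\langle g\rangle}\theta\,\U_\eps(\varphi)+o(1),\label{av1}\\
\eps^d\sum_{\substack{\text{\rm entry marks }(r,y)\\ a<r\le b}}u(r,y)\varphi(\eps y)\,G(\tau_{r,y}\eta)&=\frac{Q[G]}\theta\,\U_\eps(\varphi)+o(1).\label{av2}
\end{align}
\end{proposition}

We postpone the proof to the Appendix. The proposition and the ergodic theorem will be applied only to a countable list of functions that does not depend on the starting points. Note that along our subsequence
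$$
\U_\eps(\varphi)\to E\Big[\Psi\int_a^b\one_{\{t<\bar\zeta\}}\varphi(Y_t)\,dt\Big].
$$

\medskip\noindent{\it The diffusion term.}
For a local function $f$ consider the test function
$$
\varphi^\eps(t,y)=\varphi(\eps y)-\eps f(\tau_y\eta_t)\cdot\nabla\varphi(\eps y).
$$
It is a step function of $t$. By the ergodic theorem it has $O(\eps^{-d})$ jumps in $(a,b]\times\mathbb Z^d$, each of size $O(\eps)$. Since $u$ is bounded, these jumps contribute $O(\eps)$ to Dynkin's formula. Thus
\begin{equation}\label{dyn}
E^\eps\big[\Psi\big(\varphi(Z^\eps_{b\wedge\zeta})-\varphi(Z^\eps_{a\wedge\zeta})\big)\big]=-\int_a^b\eps^{d-2}\En_t(u,\varphi^\eps)\,dt+O(\eps).
\end{equation}
With $w(y,z)=\nabla\varphi(\eps y+\eps z/2)$ we have
$$
\varphi^\eps(t,y+z)-\varphi^\eps(t,y)=\eps\big(z-\nabla f(\tau_y\eta_t,z)\big)\cdot w(y,z)+O(\eps^2),
$$
and the remainder is supported on $O(\eps^{-d})$ vertices. By \eqref{energy} and the Cauchy--Schwarz inequality, the remainder contributes $O(\eps)$ to \eqref{dyn}. In the same way, using the ergodic theorem, replacing $z-\nabla f$ by $\Phi$ costs at most $C\|z-\nabla f-\Phi\|+o(1)$, with $C$ independent of $f$.

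The product $\Phi\cdot w$ changes sign when an edge is reversed. After summation by parts, the main term of \eqref{dyn} is therefore
\begin{multline*}
\int_a^b\eps^{d-1}\sum_yu(t,y)\sum_z\eta_t(y,y+z)\,\Phi(\tau_y\eta_t,z)\cdot w(y,z)\,dt\\
=\frac12\int_a^b\eps^d\sum_yu(t,y)\,\mathrm{Tr}\big(\Gamma'(\tau_y\eta_t)\nabla\nabla\varphi(\eps y)\big)\,dt+O(\eps).
\end{multline*}
Here we expanded $w$ around $\eps y$ and used the second relation in \eqref{corr}. By \eqref{av1} and \eqref{sigma}, the last expression is $\frac12\sigma^2\U_\eps(\Delta\varphi)+o(1)$. Let $\eps\to0$, and then take $f$ along a minimizing sequence in \eqref{corr}. This gives
\begin{equation}\label{m1}
E\big[\Psi\big(\varphi(Y_b)-\varphi(Y_a)\big)\big]=\frac{\sigma^2}2E\Big[\Psi\int_a^b\one_{\{t<\bar\zeta\}}\Delta\varphi(Y_t)\,dt\Big].
\end{equation}

\medskip\noindent{\it The trapping term.}
The walk cannot leave the infinite cluster by a jump, and almost surely it does not jump at a flip time. So it is trapped exactly at the first entry mark that it meets. For an entry mark $(r,y)$ with $r>a_0$ this means that $E^\eps[\Psi;\zeta=r,X_r=y]=\eps^du(r,y)$. Hence \eqref{av2} with $G=1$ yields
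\begin{equation}\label{m2}
E\big[\Psi\varphi(Y_{\bar\zeta});\ a<\bar\zeta\le b\big]=\kappa E\Big[\Psi\int_a^b\one_{\{t<\bar\zeta\}}\varphi(Y_t)\,dt\Big].
\end{equation}
Subtracting \eqref{m2} from \eqref{m1} and letting $a_0\uparrow a$, we find that
$$
\varphi(Y_t)\one_{\{t<\bar\zeta\}}-\int_s^t\one_{\{r<\bar\zeta\}}\Big(\frac{\sigma^2}2\Delta\varphi-\kappa\varphi\Big)(Y_r)\,dr
$$
is a martingale for the filtration of the killed process. This martingale problem is well posed \cite[Ch.~4, Theorem 4.1]{EK}. Thus $(Y_{s+\cdot}-x,\bar\zeta-s)$ has the law of $(\sigma W_{\cdot\wedge\mathbf e},\mathbf e)$.

\medskip\noindent{\it The sojourn.}
For $\eta$ with $0\notin\I_0$ put
$$
H_j(\eta)=\sup_{\eps\le1/j}\|\Pi^\eps_{0,0}-\Pi_{0,0}\|_{TV}+\Pi_{0,0}(\text{the record is not $j$-good}).
$$
By Lemmas \ref{Lrec} and \ref{Lreg} and dominated convergence, $Q[H_j]\to0$ as $j\to\infty$.

For $\lambda\in\mathbb N$ let $G(\eta)=\int e^{-\lambda r}\nu_\eta(dr)$. Given the path up to trapping at $(r,y)$, the conditional mean of $e^{-\lambda D^\eps}$ differs from $G(\tau_{r,y}\eta)$ by at most $H_j(\tau_{r,y}\eta)$ when $\eps\le1/j$. Since $u\le C_0$, by \eqref{erg} the total effect of this difference on the sum in \eqref{av2} is at most $CQ[H_j]+o(1)$. We conclude from \eqref{av2}, \eqref{kappa} and \eqref{m2} that
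$$
E\big[\Psi\varphi(Y_{\bar\zeta})e^{-\lambda\bar D};\ a<\bar\zeta\le b\big]=\int e^{-\lambda r}\nu(dr)\cdot E\big[\Psi\varphi(Y_{\bar\zeta});\ a<\bar\zeta\le b\big].
$$
Let $\varphi\uparrow1$ and $a_0\uparrow a$, sum over the intervals $(a,b]$ of a partition of $(s,\infty)$, and let its mesh tend to zero. Since $Y$ is continuous and stopped at $\bar\zeta<\infty$, it follows that $\bar D$ has law $\nu$ and is independent of $(Y,\bar\zeta)$.

In the same way, the probability that $a<\zeta\le b$, $|Z^\eps_\zeta|\le L$ and the record is not $j$-good is at most $C(a,b,L)Q[H_j]+o(1)$. Letting $j\to\infty$, and then $a\downarrow s$ and $b,L\to\infty$, we obtain \eqref{good}.
\end{proof}

\section{Invariance principle for the two-component process}\label{S3}

We now join the cycles together. Put
$$
k^\eps_t=\inf\{r\ge0:\ X_{t+r}\in\I_{t+r}\},\qquad \mathcal S=\mathbb R^d\times[0,\infty].
$$

The limit process is built from independent ingredients: an initial value $k_0\in[0,\infty)$, a standard Brownian motion $W$, exponential variables $\mathbf e_1,\mathbf e_2,\dots$ with rate $\kappa$, and variables $D_1,D_2,\dots$ with law $\nu$. The component $k$ decreases at unit speed until it reaches zero. It stays at zero for the time $\mathbf e_1$, jumps to $D_1$, decreases to zero, stays there for the time $\mathbf e_2$, and so on. The spatial component is
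\begin{equation}\label{limit}
Z_t=\sigma W_{A_t},\qquad A_t=\int_0^t\one_{\{k_r=0\}}dr .
\end{equation}
The pair $(Z,k)$ is a Markov process. On smooth functions with bounded derivatives its generator acts by
$$
\mathcal LF(x,k)=\begin{cases}\displaystyle\frac{\sigma^2}2\Delta_xF(x,0)+\kappa\int\big(F(x,r)-F(x,0)\big)\nu(dr),&k=0,\\[3mm]-\partial_kF(x,k),&k>0.\end{cases}
$$

\begin{theorem}\label{T2}
Let $d\ge2$ and $p\in(p_c,1)$, and assume {\rm(A1)--(A2)}. For $\mathbf P$-a.e.\ $\eta$, under $P^\eps_{0,0}$,
$$
(Z^\eps,k^\eps)\ \Rightarrow\ (Z,k)\quad\text{in the Skorokhod space }D_{\mathcal S}[0,\infty)\quad\text{as }\eps\to0 .
$$
The parameters $\sigma,\kappa,\nu$ are given by \eqref{sigma} and \eqref{kappa}, and $k_0$ has law $\nu_\eta$.
\end{theorem}

\begin{proof}
Theorem \ref{T1} holds along arbitrary sequences of starting points. Its conclusions are therefore uniform over the set $\mathcal R^\eps_m$ of $m$-regular points $(s,x)$ with $x\in\I_s$, $|s|\le m$ and $|\eps x|\le m$.

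Let $s_1=k_0^\eps$ and let $s_2,s_3,\dots$ be the ends of the successive cycles. We claim that for each $i$
\begin{equation}\label{ind}
\lim_{m\to\infty}\liminf_{\eps\to0}P^\eps_{0,0}\big((s_i,X_{s_i})\in\mathcal R^\eps_m\big)=1 .
\end{equation}
For $i=1$ this follows from Lemmas \ref{Lrec} and \ref{Lreg}. Lemma \ref{Lrec} also shows that the law of $s_1$ tends to $\nu_\eta$ and that $\sup_{t\le s_1}|Z^\eps_t|\to0$ in probability.

Suppose that \eqref{ind} holds for some $i$. By the strong Markov property and Theorem \ref{T1}, the conditional law of the $i$-th cycle given the past converges in probability to the law of $(\sigma W_{\cdot\wedge\mathbf e},\mathbf e,D)$. By \eqref{good}, the displacement of $Z^\eps$ during the sojourn in this cycle tends to zero in probability, and \eqref{ind} holds for $i+1$.

Thus, for each $n$, the initial delay and the first $n$ cycles converge jointly to independent limits. The lengths of the free stretches and of the sojourns in these cycles have positive limits. Concatenation then gives locally uniform convergence of the first component and Skorokhod convergence of the second, on an almost surely convergent representation. Since $\mathbf e_1+\dots+\mathbf e_n\to\infty$, the theorem follows.
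\end{proof}

\begin{remark}\rm
If $0\in\I_0$, then $k_0=0$ and the limit law is deterministic. Otherwise it depends on $\eta$ through the first waiting time only. Integrating over $\eta$ gives convergence under $\mathbb P^\eps$, with $k_0$ distributed according to $\mathbf E\nu_\eta$.
\end{remark}

\section{Memory kernel of the spatial component}\label{S4}

In this section we eliminate the variable $k$. Put
$$
K(t)=\kappa\,\nu\big((t,\infty)\big),\qquad t\ge0 .
$$

\begin{theorem}\label{T3}
{\rm(a)} We have $\mathbf E\nu_\eta=\theta\delta_0+\theta K(r)dr$. The kernel $K$ is completely monotone, and
$$
K(0)=\kappa,\qquad\int_0^\infty K(t)\,dt=\frac{1-\theta}\theta .
$$
{\rm(b)} For a Schwartz function $\varphi$, the function $v(t,x)=E[\varphi(x+Z_t)\,|\,k_0=0]$ satisfies
\begin{equation}\label{mem}
\frac\partial{\partial t}\Big(v(t,x)+\int_0^tK(t-r)\big(v(r,x)-\varphi(x)\big)dr\Big)=\frac{\sigma^2}2\Delta v(t,x),\qquad v(0,\cdot)=\varphi .
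\end{equation}
{\rm(c)} Whatever the law of $k_0$, the process $Z$ is not Markov.
\end{theorem}

\begin{proof}
A hat denotes the Laplace transform.

(a) Under $\mathbb P^\eps$ the process $k^\eps$ is stationary. By Theorem \ref{T2}, $\varpi=\mathbf E\nu_\eta$ is a stationary law for $k$, and $\varpi(\{0\})=\theta$. The identity $\int\mathcal LF\,d\varpi=0$ for $F=e^{-\lambda k}$ reads
$$
\lambda\int_{(0,\infty)}e^{-\lambda r}\varpi(dr)=\theta\kappa\big(1-\hat\nu(\lambda)\big)=\theta\lambda\hat K(\lambda).
$$
This identifies $\varpi$ and gives the integral of $K$.

The event $\{k^\eps_0>t\}$ means that the reversible process $\xi$ stays in $\{0\notin\I\}$ during $[0,t]$. Its probability is $\langle\one_{\{0\notin\I\}}\,T_t1\rangle$, where $T_t$ is the self-adjoint contraction semigroup of $\xi$ killed on leaving this set. So this probability is completely monotone in $t$. The same is true of its limit $\theta\int_t^\infty K$, and hence of $K$.

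(b) This is the usual computation for inverse subordinators, cf.\ \cite{Ch}. If $k_0=0$, the inverse of $A$ is a subordinator with unit drift and L\'evy measure $\kappa\nu$. Its Laplace exponent is $\psi(\lambda)=\lambda(1+\hat K(\lambda))$, so $\int_0^\infty e^{-\lambda t}P(A_t>a)\,dt=e^{-a\psi(\lambda)}/\lambda$. For $\beta\ge0$ the function $w(t)=Ee^{-\beta A_t}$ therefore satisfies $\hat w=\psi/(\lambda(\psi+\beta))$. Equivalently,
$$
w(t)-1+\int_0^tK(t-r)(w(r)-1)\,dr=-\beta\int_0^tw(r)\,dr .
$$
By \eqref{limit}, $Ee^{i\vartheta\cdot Z_t}=w(t)$ with $\beta=\sigma^2(\vartheta\cdot\vartheta)/2$. Fourier inversion gives \eqref{mem}.

(c) Take $t$ with $P(k_0<t)>0$. The events $F_1=\{k_0<t,\ k_t>0\}$ and $F_0=\{k_0<t,\ k_t=0\}$ have positive probability. Up to a null set, $F_1$ is the event that $Z_t\ne0$ and $Z$ is constant just before $t$. It is also the event that $Z_t\ne0$ and $Z$ is constant just after $t$.

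If $Z$ were Markov, $F_1$ would be conditionally independent of itself given $Z_t$, and thus determined by $Z_t$. This is impossible, because on each of $F_0$ and $F_1$ the law of $Z_t$ is a mixture of nondegenerate Gaussian laws and so is equivalent to Lebesgue measure.
\end{proof}

By (a), $K$ is a mixture of exponentials. Thus \eqref{mem} has the form of the multiple-rate mass transfer model of \cite{HG}.

\begin{remark}\rm
For dynamical percolation the rate $\kappa$ is explicit. By stationarity, $Q[1]$ is also the mean rate at which the origin joins the infinite cluster. This happens when a closed edge that is pivotal for $\{0\in\I\}$ opens. Hence, by Russo's formula \cite{Gr},
$$
\kappa=\frac{p(1-p)}{\theta}\sum_e\pi\big(e\text{ is pivotal for }\{0\in\I\}\big)=p(1-p)\frac{\theta'(p)}{\theta(p)} .
$$
Moreover, the memory decays exponentially:
$$
(1-p)^{2d}e^{-2dpt}\le\theta\int_t^\infty K(r)\,dr\le(1-\theta)e^{-\theta t}.
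$$
The left-hand side is the probability that the origin stays isolated during $[0,t]$. For the right-hand side, note that $\mathcal G$ has spectral gap one and that $\mathrm{Var}_\pi g\ge\theta\langle g^2\rangle$ for $g$ supported in $\{0\notin\I\}$. So $\|T_t\|\le e^{-\theta t}$ for every $\eps$.
\end{remark}

\section{Scaling limits on other time scales}\label{S5}

We now let the observation time $T=T_\eps$ depend on $\eps$. The only restriction is $T/\eps^2\to\infty$, which means that the walk attempts many steps. In this section we work under the annealed law.

\begin{theorem}\label{T4}
Let $\eps\to0$ and $T/\eps^2\to\infty$. Under $\mathbb P^\eps$ the process $(T^{-1/2}Z^\eps_{Tt})_{t\ge0}$ converges in law, in the Skorokhod topology,
\begin{itemize}
\item[\rm(a)] to $\sigma\chi W$ if $T\to0$, where $\chi$ is a Bernoulli variable with mean $\theta$, independent of $W$;
\item[\rm(b)] to $(T_0^{-1/2}Z_{T_0t})_{t\ge0}$ if $T\to T_0\in(0,\infty)$, where $k_0$ has law $\theta\delta_0+\theta K(r)dr$;
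\item[\rm(c)] to $\sigma\sqrt\theta\,W$ if $T\to\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (b) follows from Theorems \ref{T2} and \ref{T3}. For the other parts we use a martingale approximation that is uniform in $T$.

For a field $\psi$ let $X^\psi_t$ be the sum of $\psi(\xi_{r-},X_r-X_{r-})$ over the jumps of the walk in $(0,t]$. For a local function $f$ let $N^f_t$ be the sum of the increments of $f(\xi)$ caused by flips of edges in $(0,t]$. The stationary process $\xi$, together with the jumps of $X$, is reversible, and both sums change sign under time reversal. As in Lemma \ref{Ldisp}, each of them is half the difference of a forward and a backward martingale. Doob's inequality gives
$$
\mathbb E^\eps\sup_{r\le t}|X^\psi_r|^2\le Ct\eps^{-2}\|\psi\|^2,\qquad\mathbb E^\eps\sup_{r\le t}|N^f_r|^2\le C_ft .
$$
We have $X_t=X^\Phi_t+X_t^{z-\nabla f-\Phi}+f(\xi_t)-f(\xi_0)-N^f_t$. With $M_t=\eps T^{-1/2}X^\Phi_{Tt}$ it follows that
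$$
\mathbb E^\eps\sup_{t\le L}|T^{-1/2}Z^\eps_{Tt}-M_t|^2\le CL\|z-\nabla f-\Phi\|^2+C_f\big(\eps^2/T+L\eps^2\big).
$$
By \eqref{corr} the left-hand side tends to zero, and $M$ is a martingale. Its predictable bracket is $T^{-1}\int_0^{Tt}\Gamma(\xi_r)dr$. The Lindeberg condition holds because $\|\Phi\|<\infty$ and $\sqrt T/\eps\to\infty$.

If $T\to\infty$, approximate $\Gamma$ in $L^1(\pi)$ by bounded functions and use the first bound in \eqref{var}. The bracket tends to $\theta\sigma^2t\,\mathrm{Id}$ in $L^1$, and (c) follows from the martingale central limit theorem \cite[Ch.~VIII, \S3]{JS}.

Let $T\to0$. Every function in the kernel of $\mathcal A$ is a.s.\ constant on $\{0\in\I\}$, by uniqueness of the infinite cluster and ergodicity of $\pi$. By \eqref{sigma}, the entries of $\Gamma-\sigma^2\one_{\{0\in\I\}}\mathrm{Id}$ are thus $L^1$ limits of bounded functions orthogonal to this kernel. The second bound in \eqref{var} shows that the bracket differs from $\sigma^2T^{-1}\int_0^{Tt}\one_{\{X_r\in\I_r\}}dr\,\mathrm{Id}$ by $o(1)$ in $L^1$. By \eqref{met}, with probability $1-O(T)$ the integrand equals $\chi=\one_{\{0\in\I_0\}}$ throughout. The martingale central limit theorem, applied conditionally on $\chi$, gives (a).
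\end{proof}

\begin{remark}\rm
In the notation of \cite{PSS}, $T=\mu n$, where $n$ is the observation time. Theorem \ref{T4} thus lists all subsequential diffusive limits as $\mu\to0$ and $n\to\infty$. The variance in (c) agrees with the limit of the diffusion constant found in \cite[Remark 1.8]{ZP}.
\end{remark}

\section*{Appendix: Proof of Proposition \ref{P1}}

Constants below may depend on $C_0,a_0,b,\varphi$ and on bounds for $g$ and $G$. They do not depend on the auxiliary parameters $\ell,\delta,R,m$.

For $\ell\in(0,1)$ divide $\mathbb R^d$ into cubes $\square$ of side $\ell$, and keep those that meet the support of $\varphi$. Let $\varphi_\square$ be the value of $\varphi$ at the centre of $\square$, and let $\square^*$ be the concentric cube of side $3\ell$. Denote by $U_\square(t)$ the mean of $u(t,\cdot)$ over $\I_t\cap\eps^{-1}\square^*$ (zero if this set is empty), and put
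$$
V_\square(t)=\eps^d\sum_{y\in\I_t\cap\eps^{-1}\square^*}|u(t,y)-U_\square(t)| .
$$
We first show that
\begin{equation}\label{osc}
\limsup_{\eps\to0}\int_{a_0}^b\sum_\square V_\square(t)\,dt\le C\ell .
\end{equation}
The Poincar\'e inequality is used here in the same spirit as in \cite{MP}.

Choose $n_1$ with $\pi(0\in\I,\ n_0\le n_1)>0$. By Fubini's theorem, almost surely the spatial ergodic theorem applies to $\eta_t$ for almost every $t$. For such $t$ and $\eps\le\eps_0(t)$, each of the finitely many cubes $\eps^{-1}\square$ contains a point $y\in\I_t$ with $n_0(\tau_y\eta_t)\le n_1$. Apply \eqref{poin} around this point with $n=\lceil2\ell/\eps\rceil$. The enlarged balls have bounded overlap, so
$$
\eps^d\sum_\square\sum_{y\in\I_t\cap\eps^{-1}\square^*}|u(t,y)-U_\square(t)|^2\le C\ell^2\eps^{d-2}\En_t(u),\qquad\eps\le\eps_0(t).
$$
The left-hand side is bounded uniformly in $t$ and $\eps\le\ell$, and the measure of $\{t\in[a_0,b]:\eps_0(t)<\eps\}$ tends to zero. Now \eqref{energy} and the Cauchy--Schwarz inequality give \eqref{osc}.

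\medskip\noindent{\it Proof of \eqref{av1}.}
Suppose first that $g$ is bounded. Put
$$
\U_{\eps,\ell}=\int_a^b\sum_\square\ell^d\varphi_\square U_\square(t)\,dt .
$$
On the left-hand side of \eqref{av1} only points $y\in\I_t$ contribute. Replace $u(t,y)\varphi(\eps y)$ by $U_\square(t)\varphi_\square$ for $\eps y\in\square$. By \eqref{osc} this costs $O(\ell)+o(1)$. For almost every $t$ we have $\eps^d\sum_{\eps y\in\square}g(\tau_y\eta_t)\to\ell^d\langle g\rangle$. By bounded convergence the left-hand side of \eqref{av1} is $\langle g\rangle\,\U_{\eps,\ell}+O(\ell)+o(1)$. The choice $g=\one_{\{0\in\I\}}$ shows that
\begin{equation}\label{Ul}
\U_\eps(\varphi)=\theta\,\U_{\eps,\ell}+O(\ell)+o(1).
\end{equation}
Since $\ell$ is arbitrary, \eqref{av1} follows for bounded $g$. A general $g$ is replaced by its truncation $g_n$ at level $n$. Since $u\le C_0$, the ergodic theorem bounds the error by $C\langle|g-g_n|\rangle+o(1)$, with $C$ independent of $n$.

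\medskip\noindent{\it Proof of \eqref{av2}.}
Fix $m\in\mathbb N$ and $R\ge2$. Divide $(a,b]$ into intervals $J$ of equal length $\delta$, so small that
$$
3\delta\le1/m,\qquad2\delta<a-a_0,\qquad\ell:=R\sqrt\delta<1 .
$$
Write $J'=J-2\delta$.

Let $(r,y)$ be a backward $m$-regular entry mark with $r\in J$ and $\eps y\in\square$. For $t\in J'$ we have $\delta<r-t<3\delta$ and
$$
u(r,y)=\sum_{y'}u(t,y')\,q(t,y';r,y).
$$
The weights $q(t,y';r,y)$ have sum at most one and vanish for $y'\notin\I_t$. By Lemma \ref{Lnash} they are at most $C\eps^d\delta^{-d/2}$. The vertex $y$ belongs to the infinite cluster just before time $r$, so the backward version of Lemma \ref{Lshort} applies, with parameters $3\delta$ and $R/\sqrt3$. It shows that the total weight of $\eps^{-1}\square^*$ is at least $1-C(R^{-1}+R^d\sqrt\delta)$. Consequently
$$
|u(r,y)-U_\square(t)|\le C\big(R^{-1}+R^d\sqrt\delta\big)+C\delta^{-d/2}V_\square(t).
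$$
Averaging over $t\in J'$ we obtain, for small $\eps$ and all such marks,
\begin{equation}\label{trace}
\Big|u(r,y)-\frac1\delta\int_{J'}U_\square\,dt\Big|\le C\big(R^{-1}+R^d\sqrt\delta\big)+C\delta^{-1-d/2}\int_{J'}V_\square\,dt .
\end{equation}

By \eqref{erg}, the cell $J\times\eps^{-1}\square$ contains $(Q[1]+o(1))\,\delta\ell^d\eps^{-d}$ entry marks. Of these, $(Q_m+o(1))\,\delta\ell^d\eps^{-d}$ are not backward $m$-regular, where
$$
Q_m=Q\big[(0,0)\text{ is not backward $m$-regular}\big].
$$
For the latter marks we bound the left-hand side of \eqref{trace} by $C_0$. By Lemma \ref{Lreg}, $Q_m\to0$ as $m\to\infty$.

On the left-hand side of \eqref{av2} replace $u(r,y)\varphi(\eps y)$ by $\varphi_\square\,\delta^{-1}\int_{J'}U_\square\,dt$. Note that $\delta\ell^d\cdot\delta^{-1-d/2}=R^d$. By \eqref{trace} and \eqref{osc}, the total error is at most
$$
C\big(R^{-1}+R^d\sqrt\delta+R^d\ell+Q_m\big)+o(1).
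$$
By \eqref{erg} and \eqref{Ul}, the sum obtained after the replacement equals
$$
Q[G]\int_{a-2\delta}^{b-2\delta}\sum_\square\ell^d\varphi_\square U_\square\,dt+o(1)=\frac{Q[G]}\theta\,\U_\eps(\varphi)+O(\delta+\ell)+o(1).
$$
Thus the upper limit of the absolute error in \eqref{av2} is at most $C(R^{-1}+R^{d+1}\sqrt\delta+Q_m)$. Letting $\delta\to0$, then $R\to\infty$ and $m\to\infty$, proves \eqref{av2}. \qed

\end{document}
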